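# Beyond the exponent 3/5 for transversal fluctuations in Poissonian first passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bakhtin and Wu proved that the transversal fluctuation exponent of their planar first passage percolation model is at least 3/5. We prove that it is at least $3/5+\varepsilon$ for an absolute constant $\varepsilon>0$. The bound holds with probability tending to one, at every large distance, for both point-to-line and point-to-point minimizers. The main step shows that nearly optimal paths often visit a polynomially sparse set that can be predicted from a half-plane.

## 1. Introduction

Let $\omega$ be a Poisson process of unit intensity on $\mathbb R^2$. A *path* is a polygonal curve with finitely many segments, possibly self-intersecting. Write $L(\gamma)$ for its length and $N(\gamma)$ for the number of distinct points of $\omega$ on it. Given $c,t>0$, its action is
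$$A(\gamma)=\frac{L(\gamma)^2}{2ct}-N(\gamma).\tag{1}$$
Let $\Lambda_t=\{t\}\times\mathbb R$. By [BW, Lemma 1], the Bakhtin–Wu minimizer $\mathcal M_t$ with travel time $ct$ minimizes (1) among paths from $0$ to $\Lambda_t$. Their exponent is
$$\xi=\sup\Big\{a:\ \limsup_{t\to\infty}\mathbb P\big(\mathcal M_t\subset\mathbb R\times[-t^a,t^a]\big)<1\Big\}.$$

**Previous results.** Bakhtin and Wu [BW] proved $\xi\ge3/5$ for sufficiently small $c$. The same value was obtained in related models:

- by Licea, Newman and Piza [LNP], for a variant of the exponent in lattice first passage percolation;
- by Wüthrich [W], for Brownian motion in a Poissonian potential;
- by Petermann [P], and Bezerra, Tindel and Viens [BTV], for Gaussian polymers;
- by Dembin, Elboim, Hadas and Peled [DEHP], for one-dimensional minimal surfaces in a planar random environment.

Recent polynomial improvements for rotationally invariant models [BSS2, AB] concern *upper* bounds on fluctuations. The predicted exponent $2/3$ is known in exactly solvable models, for example [J]. To my knowledge, no lower bound above $3/5$ was known for (1), or for any comparable model with short-range, light-tailed disorder and no exact solvability.

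**Theorem 1.** *There is an absolute constant $\varepsilon>0$ with the following property. Let $0<c<1/8$, and let the target be either $\Lambda_t$ or the point $(t,0)$. For all sufficiently large $t$,*
$$\mathbb P\Big(\text{some minimizer of }A\text{ from }0\text{ to the target lies in }\mathbb R\times[-t^{3/5+\varepsilon},t^{3/5+\varepsilon}]\Big)\le t^{-\varepsilon}.$$
*In particular, $\xi\ge 3/5+\varepsilon$.*

The constant $\varepsilon$ is small and is not computed. The proof does not reach $2/3$.

**Idea of the proof.** Adding Poisson points at intensity $\eta$ to a $t\times W$ tube is undetectable if $\eta^2tW\ll1$, and it gains about $\eta t$. Moving a path sideways by $W$ costs about $W^2/t$. Balancing these gives $W=t^{3/5}$.

We add points only to a random set of density $t^{-\kappa}$. Membership in this set depends only on the environment to the right, so the entropy cost drops by the factor $t^{-\kappa}$. Nearly optimal paths visit the set often, so the gain is essentially unchanged.

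The set comes from a bias. Along a nearly optimal path, the average cost of crossing a slab is at most about the time constant times the slab's width. From a typical point, the best crossing costs more. We show that, for a positive fraction of scales, the difference is comparable to the fluctuations. Testing for this bias on order $\log t$ disjoint slabs gives a polynomially sparse set.

**Credits.** The fluctuation scale and the chaining estimates in Section 3 follow ideas of [BSS1]; see also [AB]. The doubling argument in Lemma 2 is from [HN]. Lemma 7 is a version of the Newman–Piza bound [NP], proved by a perturbation as in [BC]. Shearing the environment and comparing tubes follow [DEHP] and [P]. The main new ingredients are Proposition 11 and its use in an adapted perturbation. All model-specific estimates are proved below.

**Conventions.** We write $u=(u_1,u_2)$ and $e_1=(1,0)$. Until Section 6, $C$ denotes an absolute constant that may change from line to line, and $C_\lambda$ may depend on $\lambda$. We use the norm $\|X\|=\inf\{b>0:\mathbb Ee^{|X|/b}\le2\}$. Summing exponential moments and applying Jensen's inequality shows that, if $\|X_k\|\le Cb$ for all $k$, then
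$$\Big\|\max_{1\le k\le n}|X_k|\Big\|\le C'b\log(2n),\qquad \Big\|\sup_{k\in\mathbb Z}(X_k-b|k|)_+\Big\|\le C'b.\tag{2}$$
No independence is needed in (2).

## 2. A linear cost

Let $\rho(v)\ge0$ be the supremum of $N(\gamma)-4L(\gamma)$ over paths starting at $v$. This function is $4$-Lipschitz. List the Poisson points of a path in order of first visit. The Mecke formula then gives, for fixed $v$,
$$\mathbb Ee^{2\rho(v)}\le\sum_{k\ge0}\Big(e^2\int_{\mathbb R^2}e^{-8|x|}dx\Big)^k=\sum_{k\ge0}(\pi e^2/32)^k<4.$$
Put $\rho_R=1+\sup_{|v|\le R}\rho(v)$ for $R\ge2$. Then $\mathbb Ee^{2\rho_R}\le CR^2$, so
$$\|\rho_R\|\le C\log R,\qquad \mathbb P(\rho_R>\log^2R)\le R^{-2}\quad\text{for large }R.\tag{3}$$

For $\lambda\ge8$ let $H_\lambda(\gamma)=\lambda L(\gamma)-N(\gamma)$, and let $H_\lambda(u,v)$ be its infimum over paths from $u$ to $v$. If $v$ is an endpoint of $\gamma$, then
$$\tfrac\lambda2L(\gamma)-\rho(v)\le H_\lambda(\gamma)\le\lambda L(\gamma).\tag{4}$$
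The minimizers used below exist: competitors stay in a bounded region and can be straightened between the finitely many Poisson points there.

We use two operations on paths.

*Cutting.* If a path is cut into consecutive pieces, its cost is at least the sum of their costs.

*Gluing.* Suppose $\gamma_1$ ends at $v$ and $\gamma_2$ starts at $v$. Follow $\gamma_1$ until it first meets $\gamma_2$, and then follow $\gamma_2$. Call the result $\gamma$, and let $D\ge0$ be the discarded length. The two retained pieces share only one point, and both discarded pieces have $v$ as an endpoint. By (4),
$$H_\lambda(\gamma)+\tfrac\lambda2D\le H_\lambda(\gamma_1)+H_\lambda(\gamma_2)+2\rho(v)+1.\tag{5}$$

**Lemma 2.** *There is $\mu=\mu(\lambda)\in[\lambda/2,\lambda]$ such that $\mathbb E|H_\lambda(0,ne_1)-\mu n|\le C\lambda n^{2/3}$ for all real $n\ge2$.*

*Proof.* Let $h(n)=\mathbb EH_\lambda(0,ne_1)$. By (5), $h+C$ is subadditive. Hence $\mu=\lim h(n)/n$ exists and $h(n)\ge\mu n-C$. The bounds on $\mu$ follow from (4).

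By (4), a geodesic from $0$ to $ne_1$ has length at most $2n+\rho(0)/4$, so it visits at most $8n+2\rho(0)$ points. Deleting one of these points raises the minimum by at most one, and deleting any other point has no effect. The Poisson Poincaré inequality and the Mecke formula [LP] give
$$\operatorname{Var}F\le\mathbb E\sum_{x\in\omega}\big(F(\omega)-F(\omega\setminus\{x\})\big)^2$$
for square-integrable $F$. Therefore $\operatorname{Var}H_\lambda(0,ne_1)\le Cn$.

The function $H_\lambda(0,\cdot)$ is $\lambda$-Lipschitz. Using isotropy and $\lceil n^{1/3}\rceil$ equally spaced points on a circle, we obtain
$$\mathbb E\min_{|v|=n}H_\lambda(0,v)\ge h(n)-C\lambda n^{2/3}.$$
Cut a geodesic from $0$ to $2ne_1$ when it first reaches distance $n$ from $0$, and when it is last at distance $n$ from $2ne_1$. The middle piece costs at least $-\rho_n$. Thus $h(2n)\ge2h(n)-C\lambda n^{2/3}$. Iterating gives $h(n)\le\mu n+C\lambda n^{2/3}$. ∎

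## 3. Estimates at the fluctuation scale

Set $T=H_\lambda/\mu$ and $T_n=T(0,ne_1)$. In Sections 3–5, "cost" refers to $T$. From (4) and (5),
$$\tfrac12L(\gamma)-\rho(v)\le T(\gamma)\le2L(\gamma),\qquad T(u,u')\le T(u,v)+T(v,u')+\rho(v)+1,\tag{6}$$
where in the first inequality $v$ is an endpoint of $\gamma$.

Let $q(n)=\|T_n-n\|$. Since $|T_n-n|\le n+\rho(0)$, Lemma 2 gives $q(n)=o(n)$, uniformly in $\lambda\ge8$. With $\beta=1/10$, define for $\ell\ge1$
$$Q_\ell=\ell^\beta\max\Big\{1,\sup_{1\le n\le20\ell}n^{-\beta}q(n)\Big\},\qquad w_\ell=\sqrt{\ell Q_\ell},\qquad s_\ell=\frac{w_\ell}{\ell}=\frac{Q_\ell}{w_\ell}.$$
We write $Q,w,s$ when the scale is $\ell$. Then
$$\ell^\beta\le Q=o(\ell),\qquad Q_m\le(m/\ell)^\beta Q\ \ (1\le m\le\ell),\qquad q(n)\le CQ\ \ (n\le20\ell).\tag{7}$$
In particular $s\to0$, and we always assume $s\le1/10$. In Lemmas 3–5, 8 and 9, the thresholds for $\ell$ do not depend on $\lambda$.

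A *crossing* of $[a,b]$ is a path inside $[a,b]\times\mathbb R$ from $\Lambda_a$ to $\Lambda_b$. Its *excess* is $\operatorname{ex}(\gamma)=T(\gamma)-(b-a)$. A fixed line almost surely contains no Poisson point. Hence excesses add when crossings of adjacent intervals are concatenated, and crossing problems in slabs with disjoint interiors are independent.

Let $\gamma$ run from $u$ to $v$, with $u_1<v_1$. Take its first visit to $\Lambda_{v_1}$ and its last preceding visit to $\Lambda_{u_1}$. This *extracts* a crossing $\gamma'$, from $u'$ to $v'$ say, and (6) gives
$$T(\gamma)\ge T(\gamma')+\tfrac12|u-u'|+\tfrac12|v-v'|-\rho(u)-\rho(v).\tag{8}$$

**Lemma 3.** *For large $\ell$ there is a random variable $Z_\ell\ge0$, with $\|Z_\ell\|\le CQ$, such that:*

*(a) For all $u,v\in[0,\ell]\times\mathbb R$,*
$$T(u,v)\ge v_1-u_1+4s|v_2-u_2|-s|u_2|-Z_\ell.$$

*(b) For every $y\in\mathbb R$, some crossing of $[0,\ell]$ from $0$ to $(\ell,y)$ has excess at most $Cy^2/\ell+Z_\ell$.*

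*Proof.* In this proof $X$ denotes a nonnegative variable of norm at most $CQ$, which may change from line to line.

*Chaining.* A *cell* is a half-open rectangle of the grid $\frac\ell4\mathbb Z\times\frac w4\mathbb Z$. For $2\le j\le J=\lfloor\log_2\ell\rfloor$ put
$$u^j=2^{-j}\big(\ell(\lfloor2^ju_1/\ell\rfloor-1),\ w\lfloor2^ju_2/w\rfloor\big).$$
The point $u^-:=u^2$ depends only on the cell of $u$, and $|u-u^J|\le C$. Each step $u^{j+1}-u^j$ equals $2^{-j-1}(a\ell,bw)$ with $a\in\{1,2\}$ and $b\in\{0,1\}$. Its length exceeds its horizontal component by at most $2^{-j}Q$.

As $u$ ranges over a cell $B$, there are at most $4^j$ possible steps at level $j$. By (2) and (7), the maximum over these steps of
$$\big|T(u^j,u^{j+1})-|u^{j+1}-u^j|\big|$$
has norm at most $Cj2^{-\beta j}Q$. By (3), the gluing errors are bounded by a variable of norm $C\log^2\ell\le CQ$. Summing over $j$ gives
$$T(u^-,u)\le u_1-u_1^-+X\qquad\text{for all }u\in B.\tag{9}$$
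Replacing $-1$ by $+2$ in the definition of $u^j$ gives a point $u^+$ to the right of $B$, with $T(u,u^+)\le u_1^+-u_1+X$ on $B$.

*Proof of (a).* Fix two cells, and let $u,v$ range over them with $|u-v|\le10\ell$. By (7) and (6),
$$v_1^+-u_1^--X\le T(u^-,v^+)\le T(u^-,u)+T(u,v)+T(v,v^+)+X.$$
Hence $T(u,v)\ge v_1-u_1-X$.

Write $\Delta=v-u$. Given the cell of $u$, only boundedly many cells in each row can contain $v$. So (2) and isotropy give the following. Let $\nu$ be a unit vector, and take a rectangle of length $10\ell$ in direction $\nu$ and width $10w$. Then
$$T(u,v)\ge\Delta\cdot\nu-s|\Delta\cdot\nu^\perp|-X$$
for all $u$ in the rectangle and all $|\Delta|\le10\ell$.

Apply this with both vectors $\nu=(\sqrt{1-25s^2},\pm5s)$, using rectangles that contain $[0,\ell]\times[0,w]$. Since $s^2\ell=Q$, we obtain
$$T(u,v)\ge\Delta_1+4s|\Delta_2|-X\qquad\big(u\in[0,\ell]\times[0,w],\ |\Delta|\le10\ell\big).$$
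If $|\Delta|>10\ell$ and $\Delta_1\le\ell$, the same bound follows from $T(u,v)\ge|\Delta|/2-\rho_{2\ell}$. Translating vertically by multiples of $w$ and using (2) proves (a).

*Proof of (b).* Let $v=(\ell,y)$. If $|y|\ge\ell$, the straight segment costs at most $4y^2/\ell$. If $|y|\le\ell$, then $v_1^-=3\ell/4$ and $|v^-|-v_1^-\le C(y^2/\ell+Q)$. Glue at $v^-$ and use (7), (9), (2) and $s|y|\le Q+y^2/\ell$. This gives, simultaneously for all such $y$,
$$T(0,v)-\ell\le Cy^2/\ell+X.$$

Extract a crossing $\gamma'$, from $u'$ to $v'$, from a geodesic, and put $D=|u'|+|v-v'|$. By (a), $T(\gamma')\ge\ell-sD-X$. By (8), $T(\gamma')+D/2\le T(0,v)+2\rho_{2\ell}$. Therefore $D\le Cy^2/\ell+X$. Adding two vertical segments to $\gamma'$ costs at most $2D$ and gives the required crossing. ∎

Let $V_\ell$ be the least excess of a crossing of $[0,\ell]$ starting at $0$. Lemma 3 gives
$$|V_\ell|\le Z_\ell,\qquad\text{and every optimal crossing lies in }\{|z_2|\le Z_\ell/s\}.\tag{10}$$
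For the second statement, cut at $z$ and apply (a) twice to get $V_\ell\ge3s|z_2|-2Z_\ell$.

A *greedy path* crosses consecutive slabs optimally, starting each crossing where the previous one ended. Unless stated otherwise, it chooses the lowest optimal endpoint. Its excesses in the different slabs are independent copies of the corresponding variables $V$. Thus $k\,\mathbb EV_\ell\ge\mathbb EV_{k\ell}\ge-CQ_{k\ell}$. Letting $k\to\infty$ gives
$$\mathbb EV_\ell\ge0.\tag{11}$$

**Lemma 4.** *For large $\ell$ and every integer $k\ge1$ there is $\Xi_k\ge0$, with $\mathbb Ee^{\Xi_k/(CQ)}\le C^k$, such that the following holds. Let $\gamma$ start in $\{0\}\times[0,w)$ and end at its first visit to $\Lambda_{k\ell}$. Let $y_j$ be the height of its first visit to $\Lambda_{j\ell}$. Then*
$$T(\gamma)-k\ell\ge s\sum_{j=1}^k|y_j-y_{j-1}|-\Xi_k-2k\max_{v\in\gamma}\rho(v).$$

*Proof.* For $i\in\mathbb Z$, let $Z_{j,i}$ be the positive part of the supremum of
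$$4s|b-a|-s|a-iw|-\operatorname{ex}(\gamma')$$
over crossings $\gamma'$ of $[(j-1)\ell,j\ell]$, where $a,b$ are the initial and final heights of $\gamma'$. Lemma 3(a) gives $\|Z_{j,i}\|\le CQ$. The arrays for different $j$ are independent.

Put $i_j=\lfloor y_j/w\rfloor$. Let $\gamma_j$ be the piece of $\gamma$ between its first visits to $\Lambda_{(j-1)\ell}$ and $\Lambda_{j\ell}$. Extract from it a crossing, with initial height $a$. By (8),
$$\begin{aligned}T(\gamma_j)-\ell+2\max_\gamma\rho&\ge4s|y_j-a|+(\tfrac12-s)|a-y_{j-1}|-Q-Z_{j,i_{j-1}}\\&\ge s|y_j-y_{j-1}|+3Q|i_j-i_{j-1}|-4Q-Z_{j,i_{j-1}}.\end{aligned}$$
Define
$$\Xi_k=\sup_{i_0=0,\ i_1,\dots,i_k\in\mathbb Z}\ \sum_{j=1}^k\big(Z_{j,i_{j-1}}+4Q-3Q|i_j-i_{j-1}|\big).$$
Summing over sequences and using independence gives $\mathbb Ee^{\Xi_k/(CQ)}\le\big(2e^{4/C}\sum_{i\in\mathbb Z}e^{-3|i|/C}\big)^k$. ∎

**Lemma 5.** *There is an absolute constant $C_0$ such that, for every $K\ge1$, all $\ell\ge\ell_0(K)$ and all $n\in[\ell,K\ell]$,*
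$$\mathbb Ee^{|T_n-n|/(C_0Q_\ell)}\le C_0^K.$$

*Proof.* Divide $[0,n]$ into $k=\lceil n/\ell\rceil$ intervals of length $m\in[\ell/2,\ell]$. Concatenate optimal crossings between consecutive points $jme_1$. By Lemma 3(b), this bounds $T_n-n$ above by a sum of $k$ independent variables of norm at most $CQ_\ell$.

If $\rho(0)\le n$, a geodesic for $T_n$ has length at most $6n$. Cut it at its first visit to $\Lambda_n$ and apply Lemma 4 at scale $m$. This gives
$$n-T_n\le\Xi_k+(2k+1)\rho_{6n}.$$
If $\rho(0)>n$, the same bound holds because $n-T_n\le2\rho(0)$. Finally, $\|(2k+1)\rho_{6n}\|\le Q_\ell$ for large $\ell$, by (3). The Cauchy–Schwarz inequality completes the proof. ∎

The definition of $Q$, Lemma 5 and Jensen's inequality give, for $\ell$ large in terms of $K$,
$$Q_{K\ell}\le K^\beta\max\Big\{Q_\ell,\sup_{20\ell\le n\le20K\ell}q(n)\Big\}\le CK^2Q_\ell.\tag{12}$$

Call a jointly measurable random set $\mathcal H(\omega)\subset\mathbb R^2$ *predictable* if, for each integer $i$, its part in the column $(i-1,i]\times\mathbb R$ is determined by the restriction of $\omega$ to $(i,\infty)\times\mathbb R$. To *sprinkle* on $\mathcal H$ at intensity $\eta$ means to add to $\omega$ the points in $\mathcal H(\omega)$ of an independent Poisson process of intensity $\eta$.

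**Lemma 6.** *Let $\mathcal H$ be predictable and contained in a fixed bounded set. Sprinkling on $\mathcal H$ at intensity $\eta$ changes the law of the configuration by at most $\eta\sqrt{\mathbb E|\mathcal H|}$ in total variation, where $|\cdot|$ denotes area.*

*Proof.* Reveal the columns from right to left. Condition on both the original and the added points to the right of a column. In that column, the new configuration is then Poisson with the known intensity $1+\eta\mathbf 1_{\mathcal H}$. Its relative entropy with respect to the unit Poisson law is the area of $\mathcal H$ in the column, multiplied by
$$(1+\eta)\log(1+\eta)-\eta\le\eta^2.$$
By convexity, conditioning only on the union of the original and added points does not increase the expected relative entropy. The chain rule bounds the total relative entropy by $\eta^2\mathbb E|\mathcal H|$. Apply Pinsker's inequality. ∎

**Lemma 7.** *For fixed $\lambda$ and large $\ell$, we have $Q_\ell\ge\ell^{1/5}/C_\lambda$.*

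*Proof.* Choose an absolute $R$ with $\mathbb P(Z_\ell\le RQ)\ge0.9$. Sprinkle on $[0,\ell]\times[-Rw-1,Rw+1]$ at intensity $\eta=(\ell w)^{-1/2}/C$, with $C$ large enough that the law changes by at most $0.1$. By (10), the new value of $V_\ell$ is at least $-RQ$ with probability at least $0.8$.

On $\{Z_\ell\le RQ\}$, take an optimal crossing in the original environment. Consider the left half-discs of radius $1/(4\lambda)$ centred at its first visits to $\Lambda_i$, for integers $1\le i\le\ell$. They are disjoint, and by (10) they lie in the sprinkled rectangle. Since $\eta\ell\to\infty$, at least $\eta\ell/C_\lambda$ of them receive a point, with conditional probability tending to one.

A back-and-forth detour to such a point lowers the cost by at least $1/(2\mu)$. So the new $V_\ell$ is at most $RQ-\eta\ell/C_\lambda$ with probability at least $0.8$. It follows that $C_\lambda Q\ge(\ell/w)^{1/2}=(\ell/Q)^{1/4}$. ∎

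## 4. Many scales have a positive mean excess

In the next two lemmas, $\lambda\ge8$ may vary along the sequences considered.

**Lemma 8.** *If $\mathbb EV_\ell=o(Q)$ along a sequence $\ell\to\infty$, then $\mathbb E|V_\ell|=o(Q)$ along that sequence.*

*Proof.* Suppose not. Since $\|V_\ell\|\le CQ$ and the mean is $o(Q)$, there are $\theta>0$ and a subsequence along which
$$\mathbb P(V_\ell\ge\theta Q)\ge\theta,\qquad\mathbb P(V_\ell\le-\theta Q)\ge\theta.$$
For the optimal crossings of $[0,\ell]$ starting at $(0,y)$, define two events:

- $E^\downarrow(y)$: their excess is at least $\theta Q$, and one of them ends at height at most $y$.
- $E^\uparrow(y)$: their excess is at most $-\theta Q$, and one of them ends at height at least $y$.

By reflection symmetry, each has probability at least $\theta/2$.

By (10), we can choose $R$ so that all these crossings stay within vertical distance $Rw$ of $y$, except with probability $\theta^2/32$. Outside this exception, each event agrees with its version for crossings restricted to that rectangle. Restricted events in disjoint rectangles are independent. Thus
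$$\mathbb P\big(E^\downarrow(y)\cap E^\uparrow(y')\big)\ge\frac{\theta^2}4-\frac{4\theta^2}{32}=\frac{\theta^2}8\qquad\text{if }y'-y\ge3Rw.$$

Let $\Gamma$ be the greedy path from $0$ across $k+1$ slabs of width $\ell$, and let $y_1$ be its height after the first slab. Let $\Gamma'$ start with a cheapest crossing from $0$ to $(\ell,y_1+3Rw)$ and then proceed greedily, choosing highest optimal endpoints.

By Lemma 3(b) and (10), there is $B=B(R)$ such that, with probability at least $1/2$, the cost of $\Gamma'$ in the first slab exceeds that of $\Gamma$ by at most $BQ$. In each later slab, require $E^\downarrow$ for $\Gamma$ and $E^\uparrow$ for $\Gamma'$. These events preserve the vertical separation and save $\Gamma'$ at least $2\theta Q$ per slab. Fix $k$ with $2k\theta\ge B+1$. Independence of the slabs and (11) give
$$0\le\mathbb EV_{(k+1)\ell}\le(k+1)\,\mathbb EV_\ell-\tfrac12(\theta^2/8)^kQ.$$
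This contradicts $\mathbb EV_\ell=o(Q)$. ∎

**Lemma 9.** *There is an absolute constant $C_1\ge1$ with the following property. For each $K\ge1$ there is $\delta=\delta(K)>0$ such that, for $\ell$ large in terms of $K$,*
$$\mathbb EV_\ell\le\delta Q_\ell\quad\Longrightarrow\quad q(n)\le C_1Q_\ell\ \text{ for all }n\in[20\ell,20K\ell].$$

*Proof.* Fix $K$. Consider any sequence of triples $(\lambda,\ell,n)$ with $\ell\to\infty$, $\mathbb EV_\ell=o(Q)$ and $n\in[20\ell,20K\ell]$. It suffices to show that eventually $q(n)\le C_1Q$. We may assume that $k=\lfloor n/\ell\rfloor$ is constant. We write $o_P(b)$ for a variable whose ratio to $b$ tends to zero in probability.

*Step 1: passage to a line.* Let $U_m=\min_{v\in\Lambda_m}T(0,v)-m$. We claim that $(U_m)_-=o_P(Q)$ whenever $m=j\ell+r$, where $j\ge1$ is a fixed integer and $0\le r=o(\ell)$.

A greedy path bounds $V_{m+w}$ above by a sum of $j$ copies of $V_\ell$ and one copy of $V_{r+w}$. By Lemma 8, (7) and (10), this sum is $o(Q)$ in $L^1$. Together with (11), this gives $\mathbb E|V_{m+w}|=o(Q)$.

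We may work on the event $\{U_m\le0,\ \rho(0)\le m\}$. There an optimal path for $U_m$ has length at most $4m$. Extract from it a crossing $\gamma'$ starting at $(0,a)$. By (8) and Lemma 3(a),
$$U_m\ge\operatorname{ex}(\gamma')+|a|/2-2\rho_{4m},\qquad\operatorname{ex}(\gamma')\ge-s_m|a|-Z_m.$$
Thus $|a|\le4Z_m+8\rho_{4m}$. This is $o_P(w)$, by (12) and $Q/w\to0$.

Use Lemma 3(b) at scale $w$ to prepend a crossing from $(-w,0)$ to $(0,a)$. Since $Q_w=o(Q)$, its excess is at most $Ca^2/w+o_P(Q)$. With probability tending to one, this is at most $|a|/2+o_P(Q)$. Therefore a copy of $V_{m+w}$ is at most $U_m+o_P(Q)$, which proves the claim.

*Step 2: lower deviations.* Take $m=(k+1)\ell$. By (6),
$$n-T_n\le-U_m+\big[T(ne_1,me_1)-(m-n)\big]+\rho(ne_1)+1.$$
Hence $n-T_n\le o_P(Q)+X$ with $\|X\|\le CQ$.

*Step 3: upper deviations.* Let $(\ell,y)$ be the lowest optimal endpoint for $V_\ell$. Fix $\theta>0$ and put $m=|(\ell,\theta w)|$, so that $m-\ell\sim\theta^2Q/2$.

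If $|y|\ge\theta w$, the optimal crossing meets one of the two lines $\{z:z\cdot\nu=m\}$, where $\nu=(\ell,\pm\theta w)/m$. Cutting it there shows that
$$V_\ell\ge m-\ell+U_m^\nu-\rho((\ell,y)),$$
where $U_m^\nu$ is a rotated copy of $U_m$. The variables $V_\ell$, $(U_m^\nu)_-$ and $\rho((\ell,y))$ are all $o_P(Q)$, by Lemma 8, Step 1, (3) and (10). Hence $\mathbb P(|y|\ge\theta w)\to0$. That is, $y=o_P(w)$.

The greedy path across $k-1$ slabs of width $\ell$ therefore has excess $o_P(Q)$ and ends at height $o_P(w)$. Join it to $ne_1$ using the mirror image of Lemma 3(b). The last slab has width between $\ell$ and $2\ell$. This gives $T_n-n\le o_P(Q)+X'$ with $\|X'\|\le CQ_{2\ell}\le CQ$.

*Step 4: the norm.* By Steps 2 and 3, outside an event $F$ with $\mathbb P(F)\to0$ we have $|T_n-n|\le X''$, where $\|X''\|\le CQ$ and $C$ does not depend on $K$. Choose an absolute $C_1\ge2C_0$ with $\mathbb Ee^{X''/(C_1Q)}\le3/2$. By Lemma 5 and Cauchy–Schwarz,
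$$\mathbb Ee^{|T_n-n|/(C_1Q)}\le\tfrac32+\big(C_0^{20K}\,\mathbb P(F)\big)^{1/2}.$$
This is eventually at most $2$. ∎

Now fix an absolute integer $K\ge2$ such that $K^{1/20}\ge C_1$ and the last bound in (12) is at most $K^3Q_\ell$. Let $\delta=\delta(K)$. Call $\ell$ *good* if $\mathbb EV_\ell\ge\delta Q_\ell$.

**Proposition 10.** *For fixed $\lambda\ge8$ and large $J$, at least $J/70$ of the scales $K,K^2,\dots,K^J$ are good.*

*Proof.* At every large scale, $Q_{K\ell}\le K^3Q_\ell$. At a large scale that is not good, Lemma 9 and (12) give $Q_{K\ell}\le K^{3/20}Q_\ell$. If $b$ of the listed scales are good, Lemma 7 therefore gives
$$J/5-C_\lambda\le\log_KQ_{K^J}\le3J/20+3b+C_\lambda.$$
Thus $b\ge J/60-C_\lambda$. ∎

## 5. A sparse predictable set

For a path from $0$ to $\Lambda_t$, let $z_i=(i,y_i)$ be its first visit to $\Lambda_i$, for integers $0\le i\le t$.

**Proposition 11.** *There is an absolute constant $\kappa\in(0,1/2]$ such that, for fixed $\lambda\ge8$ and large $t$, there is a predictable set $\mathcal H$ with the following properties.*

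*(a) $\mathbb P(z\in\mathcal H)\le t^{-\kappa}$ for every $z\in\mathbb R^2$.*

*(b) With probability at least $1-1/t$, every path $\gamma$ from $0$ to $\Lambda_t$ with $T(\gamma)\le t+t^{11/12}$ has length at most $3t$ and satisfies*
$$(i-1,i]\times[y_i-1,y_i+1]\subset\mathcal H$$
*for at least $t/\log^2t$ integers $i\in[1,t]$.*

*Proof.* Let $M$ be a power of $K$, large enough for (13) and (16) below. The constants $C$ in those two displays do not depend on $M$, so $M$ is absolute.

*Step 1: a test at one scale.* For a large good scale $\ell=K^j$, define the integers $m=\ell-\ell/M$ and $g=\ell/M^3$. Put
$$Y_\ell(i,y)=\min\big\{\operatorname{ex}(\gamma')+Ms\,|a(\gamma')-y|\big\},$$
where $\gamma'$ ranges over crossings of $[i+g,i+g+m]$ and $a(\gamma')$ is its initial height. This variable depends only on the slab $[i+g,i+\ell]\times\mathbb R$. It is $Ms$-Lipschitz in $y$, and its law does not depend on $(i,y)$.

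To estimate this law, translate the interval to $[0,m]$ and take $y=0$. By Lemma 3, an optimal initial height $a$ satisfies
$$(M-1)s|a|-Z_\ell\le Y_\ell\le V_m\le Z_m.$$
Thus $\|Y_\ell\|\le CQ$ and $\mathbb Ea^2\le Cw^2/M^2$. Prepending a crossing from $(-\ell/M,0)$ to $(0,a)$, by Lemma 3(b), gives
$$\mathbb EV_\ell\le\mathbb EY_\ell+CM\,\mathbb Ea^2/\ell+CQ_{\ell/M}.$$
Since $\ell$ is good,
$$\mathbb EY_\ell\ge(\delta-CM^{-\beta})Q\ge\delta Q/2.\tag{13}$$

*Step 2: combining scales.* By Proposition 10, we can choose good scales $\ell_1<\dots<\ell_k$, all powers of $K$, such that
$$t^{1/C}\le\ell_j\le t^{1/20},\qquad\ell_{j+1}\ge M^3\ell_j,\qquad C^{-1}\log t\le k\le C\log t.$$
Define
$$\Psi(i,y)=\sum_{j=1}^k\frac{Y_{\ell_j}(i,y)}{Q_{\ell_j}},\qquad\mathcal H=\big\{(x,y):\Psi(\lceil x\rceil,y)\le\delta k/4\big\}.$$
This set is predictable. For large $t$, the function $\Psi(i,\cdot)$ is $1$-Lipschitz, since $\sum_jM/w_{\ell_j}\le1$.

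For fixed $(i,y)$, the summands depend on slabs with disjoint interiors, so they are independent. By (13) and $\|Y_\ell\|\le CQ$, a small absolute $\theta>0$ satisfies
$$\mathbb Ee^{-\theta Y_\ell/Q}\le1-\theta\delta/2+C\theta^2\le e^{-\theta\delta/3}.$$
Hence
$$\mathbb P(\Psi(i,y)\le x)\le e^{\theta x-\theta\delta k/3}.\tag{14}$$
Taking $x=\delta k/4$ proves (a).

*Step 3: a likely event.* With probability at least $1-1/t$, all of the following hold.

1. $\rho_{3t}\le\log^2(3t)$.
2. $\Psi(i,y)\ge-\log^2t$ for all integers $0\le i\le t$ and all $|y|\le3t$.
3. For each $g=\ell_j/M^3$, the variable $\Xi_n$ of Lemma 4 at scale $g$, translated by $(r,bw_g)$, is at most $CnQ_g$. Here $r,b,n$ range over the integers with $1\le r\le g$, $|b|\le3t$ and $t/(2g)\le n\le t$.

The first follows from (3). The second follows from (14), the Lipschitz bound and a union bound. In the third there are polynomially many conditions, each failing with probability at most $e^{-n}$. We work on this event from now on.

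*Step 4: the tests along a nearly optimal path.* Let $\gamma$ be as in (b). Its length is at most $3t$, by (6). Write $\operatorname{ex}[i,i']$ for the cost of its piece from $z_i$ to $z_{i'}$, minus $i'-i$. By cutting and (6),
$$\sum_{p=1}^n\operatorname{ex}[i_{p-1},i_p]\le2t^{11/12}\tag{15}$$
whenever $i_0<\dots<i_n$, $i_0\le3t^{1/20}$ and $i_n\ge t-3t^{1/20}$.

Let $I=\{1,\dots,\lfloor t-t^{1/20}\rfloor\}$, and fix a chosen scale $\ell$ with its $m$ and $g$. Apply (15) to each residue class of $I$ modulo $m$. This gives
$$\sum_{i\in I}\operatorname{ex}[i+g,i+g+m]\le2mt^{11/12}\le|I|.$$

Next take a residue class of $I$ modulo $g$. It has $n\ge t/(2g)$ elements. Lemma 4, (15) and Step 3 give, summing over this class,
$$s_g\sum_i|y_{i+g}-y_i|\le2t^{11/12}+CnQ_g+2n\rho_{3t}\le CnQ_g.$$
Summing over the classes, we get
$$\sum_{i\in I}|y_{i+g}-y_i|\le C|I|w_g\le C|I|M^{-3/2}w.$$

For large $t$ we have $Ms\le1/2$. Extracting a crossing by (8) then shows that
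$$Y_\ell(i,y_i)\le\operatorname{ex}[i+g,i+g+m]+2\rho_{3t}+Ms|y_{i+g}-y_i|.$$
Combining these estimates and using $sw=Q$,
$$\frac1{|I|}\sum_{i\in I}Y_\ell(i,y_i)\le1+2\rho_{3t}+CM^{-1/2}Q\le\frac{\delta Q}{16}.\tag{16}$$

So the average of $\Psi(i,y_i)$ over $I$ is at most $\delta k/16$. Let $\phi$ be the fraction of $i\in I$ with $\Psi(i,y_i)\le\delta k/8$. By the second condition in Step 3,
$$\delta k/16\ge(1-\phi)\,\delta k/8-\phi\log^2t.$$
Hence $\phi\ge1/(C\log t)$. For each such $i$, the Lipschitz bound gives $\Psi(i,y)\le\delta k/4$ whenever $|y-y_i|\le1$. This proves (b). ∎

## 6. Proof of Theorem 1

Fix $0<c<1/8$. Constants may now depend on $c$. Call a path *admissible* if it runs from $0$ to the chosen target, and let $\mathsf A$ be the least action of an admissible path.

### Passing from the action to the linear cost

**Lemma 12.** *There is $\lambda=\lambda(c)>8$ such that, with probability at least $1-Ct^{-1/20}$, every admissible path with $A(\gamma)\le\mathsf A+t^{9/10}$ satisfies $T(\gamma)\le t+t^{11/12}$.*

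*Proof.* The function $\mu$ is concave, because $H_\lambda(0,ne_1)$ is an infimum of affine functions of $\lambda$. Also $\mu(\lambda)-\lambda$ is nondecreasing, because paths from $0$ to $ne_1$ have length at least $n$. Therefore $\mu(\lambda)-c\lambda^2/2$ attains its maximum on $[8,\infty)$ at some $\lambda\ge1/c>8$.

Fix this $\lambda$ and write $\mu=\mu(\lambda)$. Maximality and concavity imply $\mu(\lambda\pm h)\le\mu\pm c\lambda h$ for small $h>0$. For every path,
$$A(\gamma)=H_\lambda(\gamma)-\frac{c\lambda^2t}2+\frac{(L(\gamma)-c\lambda t)^2}{2ct}.\tag{17}$$
It is thus enough to find a path from $0$ to $te_1$ with action at most $(\mu-c\lambda^2/2)t+Ct^{9/10}$.

Let $h=t^{-1/10}$. Divide the segment $[0,te_1]$ into $\lceil t^{1/4}\rceil$ segments of equal length $m$, with endpoints $v_j$. Put
$$\mathcal E_j=\max_{\lambda'\in\{\lambda,\lambda\pm h\}}\big|H_{\lambda'}(v_{j-1},v_j)-\mu(\lambda')m\big|.$$
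By Lemma 2, (3) and Markov's inequality, with probability at least $1-Ct^{-1/20}$,
$$\sum_j\mathcal E_j\le t^{4/5},\qquad H_\lambda(0,te_1)\ge\mu t-t^{4/5},\qquad\rho_t\le\log^2t.$$

On this event, let $\gamma_j^\pm$ be an $H_{\lambda\pm h}$-geodesic from $v_{j-1}$ to $v_j$. Its length $L_j^\pm$ is at most $3m$, and
$$\big[H_\lambda(\gamma_j^\pm)-\mu m\big]\pm h\big[L_j^\pm-c\lambda m\big]\le\mathcal E_j.$$
The first bracket is at least $-\mathcal E_j$. Consequently
$$H_\lambda(\gamma_j^\pm)\le\mu m+\mathcal E_j+Chm,\qquad\sum_jL_j^+\le c\lambda t+2t^{9/10},\qquad\sum_jL_j^-\ge c\lambda t-2t^{9/10}.$$

Changing one sign changes the total length by at most $3m$. So some choice of signs has total length within $Ct^{9/10}$ of $c\lambda t$. Glue the chosen paths successively. By (5), the resulting path $\gamma$ and the total discarded length $D$ satisfy
$$H_\lambda(\gamma)+\lambda D/2\le\mu t+Ct^{9/10}.$$
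Since $H_\lambda(\gamma)\ge\mu t-t^{4/5}$, we have $D\le Ct^{9/10}$. The last term of (17) is therefore at most $Ct^{4/5}$, and $\gamma$ has the required action. ∎

Use this $\lambda$ in Proposition 11, and set
$$\varepsilon=\kappa/24,\qquad W=t^{3/5+\varepsilon},\qquad G=t^{1/5+9\varepsilon},\qquad\tau=t/\log^3t,\qquad n=\lceil t^{2\varepsilon}\rceil.$$
Note that $2\varepsilon<1/20$ and $G<t^{9/10}$. Let $p$ be the probability in Theorem 1. We consider the $n$ shifts $h\in\{4W,8W,\dots,4nW\}$.

### Each shifted tube often contains a nearly optimal path

Define
$$f(x)=\min\{1,\operatorname{dist}(x,\mathbb R\setminus[0,t])/\tau\},\qquad\Phi_h(x,y)=(x,y+hf(x)).$$
The map $\Phi_h$ is piecewise affine and preserves area. It therefore preserves the law of $\omega$. It also fixes $0$ and the target, so it preserves admissibility.

Let $S_h=\Phi_h(\mathbb R\times[-W,W])$, and let $\mathsf A_h$ be the infimum of the action over admissible paths in $S_h$. Put
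$$B_h=\min\{\mathsf A,\ \mathsf A_h-G\}=\inf_{\gamma\text{ admissible}}\big(A(\gamma)-G\,\mathbf 1_{\{\gamma\subset S_h\}}\big).$$
These variables are integrable, since $N\le4L+\rho(0)$. Moreover,
$$0\le\mathsf A-B_h\le G\,\mathbf 1_{\{\mathsf A_h<\mathsf A+G\}},\qquad\mathbb E[\mathsf A-B_0]\ge Gp.$$

Let $\gamma$ attain $B_0$, and let $L$ be its length. Comparison with the straight path gives $A(\gamma)\le t/(2c)$. Since $8c<1$, this implies $L^2\le t^2+tL+t\rho(0)$. Hence $\mathbb EL^2\le Ct^2$.

Put $\sigma=h/\tau$, which is at most $1$ for large $t$. The maps $\Phi_{\pm h}$ send a unit tangent vector $v$ to $v\pm b$, where $|b|\le\sigma$. We have $|v\pm b|\le1\pm v\cdot b+\sigma^2/2$. Integrating along $\gamma$, squaring and adding gives
$$L(\Phi_h\gamma)^2+L(\Phi_{-h}\gamma)^2\le2L^2(1+3\sigma^2).$$
Shearing both the path and the environment preserves the number of points visited. Therefore
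$$B_h(\Phi_h\omega)+B_{-h}(\Phi_{-h}\omega)\le2B_0(\omega)+3\sigma^2L^2/(ct).$$
By reflection symmetry $\mathbb EB_h=\mathbb EB_{-h}$, so $\mathbb EB_h\le\mathbb EB_0+C\sigma^2t$. Since $\sigma^2t/G\le Ct^{-3\varepsilon}\log^6t$, we conclude that for large $t$
$$\mathbb P(\mathsf A_h<\mathsf A+G)\ge p-t^{-2\varepsilon}.\tag{18}$$

### Sprinkling makes that tube the best one

The $n$ rectangles
$$R_h=[\tau,t-\tau]\times[h-W-1,h+W+1]$$
are disjoint. Let $\mathsf A_h^*$ be the infimum of the action over admissible paths whose part in $[\tau,t-\tau]\times\mathbb R$ lies in $R_h$. The events
$$F_h=\{\mathsf A_h^*<\mathsf A_{h'}^*\text{ for every other shift }h'\}$$
are disjoint.

Fix $h$ and sprinkle on the predictable set $\mathcal H\cap R_h$ at intensity $\eta=G(\log^3t)/t$. Call the new configuration $\tilde\omega$. By Lemma 6 and Proposition 11(a), its law differs from that of $\omega$ in total variation by at most
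$$C\eta\sqrt{t^{1-\kappa}W}=Ct^{(19\varepsilon-\kappa)/2}\log^3t\le t^{-2\varepsilon}.\tag{19}$$

Suppose that $\omega$ lies in the event in (18) and in the events of Lemma 12 and Proposition 11(b). This has probability at least $p-Ct^{-2\varepsilon}$. Choose an admissible $\gamma\subset S_h$ with $A(\gamma)<\mathsf A+G$. By Lemma 12, Proposition 11(b) applies to $\gamma$. In particular $L(\gamma)\le3t$.

Let $r=c/16$. Discard the indices outside $[\tau+1,t-\tau]$. At least $t/(2\log^2t)$ indices $i$ remain for which the left half-disc of radius $r$ centred at $z_i$ lies in $\mathcal H\cap R_h$. These half-discs are disjoint. Given $\omega$, the number of them that receive a new point is binomial, with mean at least $G(\log t)/C$. With conditional probability at least $1-e^{-G}$, this number is at least $b=\lceil2G\rceil$.

Make back-and-forth detours to $b$ of these new points. The count $N$ increases by at least $b$. The kinetic term increases by at most
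$$\frac{(L(\gamma)+2rb)^2-L(\gamma)^2}{2ct}\le\frac{8rb}{c}=\frac b2.$$
So the action falls by at least $G$, and $\mathsf A_h^*(\tilde\omega)<\mathsf A(\omega)$.

For $h'\ne h$, the paths defining $\mathsf A^*_{h'}$ avoid $R_h$. Hence
$$\mathsf A_{h'}^*(\tilde\omega)=\mathsf A_{h'}^*(\omega)\ge\mathsf A(\omega).$$
Thus $\tilde\omega\in F_h$. By (19), $\mathbb P(F_h)\ge p-Ct^{-2\varepsilon}$.

Summing over the $n$ disjoint events gives $1\ge n(p-Ct^{-2\varepsilon})$. Therefore $p\le Ct^{-2\varepsilon}\le t^{-\varepsilon}$ for large $t$. ∎
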